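\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\NN{{\mathbb N}}\def\ZZ{{\mathbb Z}}\def\RR{{\mathbb R}}\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}\def\cP{{\mathcal P}}\def\cR{{\mathcal R}}\def\cW{{\mathcal W}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{Periodic optimization in the smooth topologies for generic hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for a $C^k$ generic Axiom A diffeomorphism without cycles, in any dimension, an open, dense and prevalent set of $C^r$ functions have a unique maximizing measure, carried by a periodic orbit. Here $1\le k\le\infty$ and $2\le r\le\infty$. This proves the Yuan--Hunt conjecture, and the prevalence form of the Hunt--Ott conjecture, for generic hyperbolic diffeomorphisms in all these topologies.

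We also prove the Anosov counterpart of the Jenkinson--Morris conjecture on Lyapunov optimizing measures, in every dimension and every $C^k$ topology, $2\le k\le\infty$.
\end{abstract}

\section{Introduction}
\subsection{Main theorems}

Ergodic optimization asks which invariant measures give the largest average to a function. Hunt and Ott \cite{HO} predicted that for a typical chaotic system and almost every smooth function the answer is a periodic orbit. Yuan and Hunt \cite{YH} conjectured the same for an Axiom A or expanding system and a topologically generic smooth function. In low regularity the latter conjecture is a theorem, due to Contreras \cite{C} for Lipschitz functions over expanding maps, and to Huang--Lian--Ma--Xu--Zhang \cite{HLMXZ} for H\"older and $C^1$ functions over hyperbolic systems.

Those proofs make a periodic orbit optimal by a perturbation modelled on the distance to the orbit. Such a perturbation is not small in $C^2$. In this paper we give a different argument, which works in all the smooth topologies and in all dimensions. It also applies to Lyapunov exponents, where the function is determined by the system.

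Let $M$ be a closed connected smooth manifold. Denote by $\cA^k$ the space of $C^k$ Axiom A diffeomorphisms of $M$ without cycles, with the $C^k$ topology. It is open in ${\rm Diff}^k(M)$ and contains the Anosov diffeomorphisms. For a continuous function $f$ put
$$\beta(f)=\max_\nu\int f\,d\nu,$$
where $\nu$ runs over the $T$-invariant Borel probability measures. A measure attaining the maximum is \emph{maximizing}. Let $\cP$ be the interior, in $\cA^1\times C^1(M)$, of the set of pairs $(T,f)$ whose maximizing measure is unique and carried by a periodic orbit.

A subset of $C^r(M)$ is \emph{prevalent} \cite{HSY} if it contains a Borel set all of whose translates have full measure for one compactly supported probability measure on $C^r(M)$. Prevalent sets are dense.

\begin{theoremalph}\label{A}
For every $1\le k\le\infty$ there is a residual set of $T\in\cA^k$ such that, for every $2\le r\le\infty$, the set $\{f\in C^r(M):(T,f)\in\cP\}$ is open, dense and prevalent in $C^r(M)$. In particular, $\cP$ meets $\cA^k\times C^r(M)$ in an open and dense set.
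\end{theoremalph}

If $T$ is Anosov, the sum of the positive Lyapunov exponents of an invariant measure is
$$\lambda^+_T(\nu)=\int\log|\det DT|_{E^u}|\,d\nu .$$

\begin{theoremalph}\label{B}
Let $2\le k\le\infty$. For an open and dense set of $C^k$ Anosov diffeomorphisms $T$ of $M$, the function $\lambda_T^+$ has exactly one minimizing measure and exactly one maximizing measure, and each is carried by a periodic orbit.
\end{theoremalph}

The first step in both proofs needs no genericity of the map.

\begin{theoremalph}\label{C}
Let $T\in\cA^1$ be arbitrary and $1\le r<\infty$. A prevalent $f\in C^r(M)$ has a unique maximizing measure, whose support is a periodic orbit or is conjugate to a linearly recurrent subshift.
\end{theoremalph}

A subshift is \emph{linearly recurrent} if, for some $C$ and all $n$, each of its words of length $n$ occurs in each of its words of length $Cn$. It then has linear complexity, so Theorem~\ref{C} gives a strong form of the low complexity predicted by Bochi \cite{Bo}.

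\medskip

Jenkinson and Morris \cite{JM} conjectured that for $k\ge2$ the Lyapunov minimizing measure of a generic $C^k$ expanding circle map is unique and periodic. Following work of Contreras--Lopes--Thieullen \cite{CLT}, the case $k=2$ was proved by Huang, Xu and Yang \cite{HXY}, who also state a $C^2$ result for the sum of the exponents of expanding maps in higher dimensions. Their paper is our starting point. Theorem~\ref{B} is the statement for Anosov diffeomorphisms, with no restriction on $k\ge 2$ or on the dimension.

The closest earlier results to Theorem~\ref{A} are the following. Gao, Shen and Zhang \cite{GSZ} treated $C^r$ functions over analytic, and over generic, expanding maps of the circle, by a method that uses dimension one. Hao, Huang, Jenkinson and Li \cite{HHJL} treated pairs $(T,f)$ with $T\in\cA^k$ and $f$ H\"older or $C^1$. Prevalence was obtained over shifts by Bochi and Zhang \cite{BZ} for super-continuous functions, and by Hao, Koval and Li \cite{HKL} for Lipschitz functions.

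\subsection{Discussion of the method and of the exceptional maps}

The generic condition on the map is explicit. A \emph{strong connection} of $S\in\cA^1$ consists of two distinct points $x,y$ of an infinite minimal set of zero topological entropy, and a nonzero covector $\xi$ at $x$ vanishing on $E^s(x)$, such that for some $0<a<b$ and $C$,
\begin{equation}\label{strong}
\|\xi\circ DS^q(S^{-q}x)\|\le Ce^{aq},\qquad d(S^{-q}x,S^{-q}y)\le Ce^{-bq}\qquad(q\ge0).
\end{equation}
Informally, $x$ and $y$ lie on one strong unstable leaf; compare \cite{BC}. We call $S$ \emph{free} if neither $S$ nor $S^{-1}$ has a strong connection. The conclusion of Theorem~\ref{A} holds for every free $T\in\cA^2$. We do not prove it for all $T$: for the remaining maps, Theorem~\ref{C} is what we obtain. Nor do we treat the conjectures of \cite{HXY} on the top Lyapunov exponent.

We perturb at random, and the proof has three steps.
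\begin{enumerate}
\item Convexity of $\beta$ shows that short, nearly optimal periodic orbits have exponentially close word frequencies. These are fractions with small denominators, so they are equal.
\item An infinite subshift with this property is linearly recurrent. Moreover, it contains a bounded number of orbits that run together for a long time, and whose futures can be permuted cyclically at almost no cost.
\item For a free map, a smooth perturbation changes that cost at a rate exponentially larger than the cost itself. By the Borel--Cantelli lemma, such a cheap permutation almost surely does not exist.
\end{enumerate}

Several ingredients come from earlier work. Morris \cite{Mo} combined Ma\~n\'e's lemma with the approximation theorem of \cite{BQ} to obtain zero entropy. Random series of perturbations are used in \cite{BZ,GSZ,HKL}. The principle that competing orbits have similar word frequencies, and the reduction to countably many subshifts of small entropy, appear in \cite{HKL} in the Lipschitz setting. The uniformity argument in Lemma~\ref{slow} is of the kind used by Damanik and Lenz \cite{DL}.

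\section{Proof of the main theorems}

We embed $M$ in $(0,1)^D\subset\RR^D$, use the induced metric, and write $\varpi$ for the nearest point projection onto $M$. The letters $C,c$ denote positive constants that may change from line to line. Let $T\in\cA^1$, with nonwandering set $\Omega(T)$. The following facts are classical; see \cite{KH,KKPW}.
\begin{itemize}
\item[(H1)] For $S$ that is $C^1$ close to $T$ there is a conjugacy $h_S:\Omega(T)\to\Omega(S)$. These maps are uniformly H\"older and tend to the identity as $S\to T$. The bundles $E^s_S,E^u_S$ vary continuously, and are uniformly H\"older when $S$ stays $C^2$ bounded. By the implicit function theorem, $h_S$, $E^s_S\circ h_S$ and $E^u_S\circ h_S$ are $C^2$ functions of $S\in{\rm Diff}^5(M)$ with values in spaces of continuous maps.
\item[(H2)] There are $C,\gamma,\varepsilon_0>0$, uniform in $S$ near $T$, with two properties. For small $\delta$, each $\delta$-pseudo-orbit in $\Omega(S)$ is $C\delta$-shadowed by an orbit in $\Omega(S)$. Two orbits in $\Omega(S)$ that are $\varepsilon_0$-close at the times $-n,\dots,n$ are $Ce^{-\gamma n}$-close at time $0$.
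\end{itemize}

We use Ma\~n\'e's lemma in the following form; see \cite{Bou} and \cite[Section 3]{HHJL}.

\begin{lem}\label{mane}
For every $\alpha$-H\"older $\varphi:\Omega(T)\to\RR$ there is $v$ with $\|v\|_{C^\alpha}\le C(T,\alpha)\|\varphi\|_{C^\alpha}$ and
$$F:=\beta(\varphi)+v\circ T-v-\varphi\ge0 .$$
\end{lem}

Any H\"older $v$ with $F\ge0$ is called a \emph{sub-action}. Its \emph{contact set} $K(v)$ consists of the points whose full orbit lies in $\{F=0\}$. The \emph{cost} of an invariant measure $\nu$ is $\beta(\varphi)-\int\varphi\,d\nu=\int F\,d\nu$. Thus $\nu$ is maximizing exactly when it is carried by $K(v)$. We say that $\varphi$ is \emph{locked} on a periodic orbit $\Gamma$ if $K(v)=\Gamma$ for every sub-action $v$.

\begin{lem}\label{open}
Let $\varphi$ be locked on $\Gamma$, and let $\varphi_n\to\varphi$ uniformly, with bounded $C^\alpha$ norms. For large $n$, the measure on $\Gamma$ is the only maximizing measure of $\varphi_n$.
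\end{lem}
\begin{proof}
Take $v_n$ from Lemma~\ref{mane}. Every subsequence has a further subsequence converging uniformly to a sub-action $v$ of $\varphi$. Along it, the sets $K(v_n)$ accumulate only on $K(v)=\Gamma$. By expansivity they eventually equal $\Gamma$.
\end{proof}

The next lemma is the theorem of Bressaud and Quas \cite{BQ}, applied to the distance to $K$ and transferred by a Markov partition.

\begin{lem}\label{BQ}
For every nonempty compact invariant $K\subset\Omega(T)$ there are periodic orbits $\Gamma_L$ in the $e^{-L}$-neighborhood of $K$ whose periods are $e^{o(L)}$ as $L\to\infty$.
\end{lem}

\paragraph{Coded sets.} A compact invariant set $K\subset\Omega(T)$ has zero entropy if and only if it has zero box dimension, by (H2) and because $T$ is Lipschitz. Such a set is totally disconnected. Cover it by the relative interiors of finitely many disjoint compact subsets of $\Omega(T)$ of diameter less than $\varepsilon_0/2$, taken from a fixed countable family. Itineraries identify $K$ with a subshift.

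A sequence is \emph{$N$-legal} if all its subwords of length $N$ occur in $K$. For large $N$, shadowing shows that every $N$-legal sequence is the itinerary of a unique point of $\Omega(T)$. These points form a subshift of finite type $K_N$, which we call a \emph{coded set}. The sets $K_N$ decrease to $K$ and their entropies tend to $0$. As $K$ and $N$ vary, only countably many coded sets occur. We transport them to nearby maps by $h_S$.

Two points of $K_N$ that agree on $[-n,n]$ are at distance at most $Ce^{-\gamma n}$. Two points that do not are at distance at least $e^{-C(n+1)}$. Hence, by mollification, each cylinder defined by positions in $[-n,n]$, $n\ge1$, has a \emph{cutoff}: a smooth function $\zeta$, equal to $1$ near the cylinder and to $0$ near the rest of $K_N$, with
\begin{equation}\label{cutoff}
\|\zeta\|_{C^r}\le e^{C(r)n}.
\end{equation}
These constants do not depend on $N$.

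\subsection{Subshifts with rigid frequencies}

For a subshift $K$, let $p(n)$ be the number of its words of length $n$. The Rauzy graph $\cG_n$ has these words as vertices and the words of length $n+1$ as edges. Its closed walks correspond to the $(n+1)$-legal periodic sequences.

A minimal subshift $K$ with an invariant measure $\mu$ has \emph{rigid frequencies} if there is an integer $R\ge2$ with the following property. For every $n\ge1$, each word $w$ of length $n$ has frequency exactly $\mu[w]$ in each $Rn$-legal periodic sequence. In particular $K$ is uniquely ergodic and the numbers $\mu[w]$ are rational. Let $Q(n)$ be their least common denominator for $|w|=n$. Note that $Q(n)$ divides $Q(n+1)$.

In this subsection $K$ is infinite and has rigid frequencies. By the Morse--Hedlund theorem, $n<p(n)<p(n+1)$. Also $p(n)\le Q(n)$.

\begin{pro}\label{LR}
There is an integer $C_0$ such that $Q(n)\le C_0n$ for all $n$. Each word $w$ of $K$ of length $n$ has $\mu[w]\ge1/(C_0n)$, and its occurrences are at least $n/C_0$ apart. Moreover, $K$ is linearly recurrent.
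\end{pro}
\begin{proof}
The graph $\cG_{Rn}$ is strongly connected, and $Q(n)$ divides the length of each of its closed walks. So there is a \emph{phase} $\pi_n$, from words of length $Rn$ to $\ZZ/Q(n)\ZZ$, that increases by one along each edge. It is uniformly distributed under $\mu$. If $H(n)$ is the entropy of the distribution of words of length $n$, then
\begin{equation}\label{HQ}
H(n)\le\log Q(n)\le H(Rn).
\end{equation}

\begin{Claim}
If $R^2n\le m\le Q(n)$, then $H(m)\le 2H(R^2n)-H(Rn)$.
\end{Claim}
\begin{proof}[Proof of the Claim]
Take two words of length $m$ with the same prefix and the same suffix of length $R^2n$. They are walks in $\cG_{R^2n}$ with the same length and the same ends. Close them up by a common walk. By rigidity, the two closed walks contain each word of length $Rn$ equally often. Hence the vertices of the two original walks have the same prefixes of length $Rn$, up to order. In both walks the $i$th prefix has phase $\pi+i$, where $\pi$ is the initial phase and $0\le i<Q(n)$. The order is therefore the same, and the two words coincide.

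So $H(m)$ is the joint entropy of the prefix and the suffix. Each of them determines the phase $\pi_{Rn}$ of the prefix. Thus $H(m)\le2H(R^2n)-\log Q(Rn)$, and \eqref{HQ} finishes the proof.
\end{proof}

Put $H_k=H(R^k)$, $\delta_k=H_{k+1}-H_k$ and $G_k=H_{k+3}+\delta_{k+1}$. Since $H$ is concave, $0\le\delta_{k+1}\le R\delta_k$. Let $k\ge2$.

If $Q(R^k)\ge R^{k+4}$, the Claim gives $\delta_{k+2}+\delta_{k+3}\le\delta_{k+1}$, that is, $G_{k+1}\le G_k$. Otherwise \eqref{HQ} gives $H_k\le(k+4)\log R$ and $H_{k-1}\ge(k-2)\log R$. Then $\delta_{k-1}\le6\log R$, so $G_{k+1}\le k\log R+C$.

By induction $G_k\le k\log R+C$ for all $k$. With \eqref{HQ}, this gives $Q(n)\le C_0n$ and the bound on $\mu[w]$. The distance between two occurrences of a word of length $n\ge R$ is a multiple of $Q(\lfloor n/R\rfloor)\ge n/R$, so it suffices to take $C_0\ge R$. Finally, a word of length $p(Rn)+Rn$ contains a closed walk of $\cG_{Rn}$, and hence every word of length $n$.
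\end{proof}

The next proposition supplies the cyclic permutation of futures. The pasts $a_i$ are already distinguished by $j$ letters, and so are the futures $b_i$, while the permutation remains legal up to depth $Bj$.

\begin{pro}\label{cycle}
There is $m_0$ such that for each integer $B\ge2$ the following holds. There are $\rho>0$ and a sequence of pairs of integers $(\ell,j)$ with $\ell\to\infty$, $j/\ell\to\rho$ and $Bj\le\ell$. For each pair there are $2\le m\le m_0$, a word $w$ of length $\ell$, and words $a_i,b_i$ $(i\in\ZZ/m\ZZ)$ of length $Bj$, such that:
\begin{enumerate}
\item all the words $a_iwb_i$ and $a_iwb_{i+1}$ occur in $K$;
\item the $a_i$ have pairwise distinct suffixes of length $j$, and the $b_i$ have pairwise distinct prefixes of length $j$.
\end{enumerate}
\end{pro}
\begin{proof}
There are arbitrarily large $n$ with $Q(2n)=Q(3n+1)$. Otherwise $Q(3n+1)\ge2Q(2n)$ for all large $n$, and $Q$ would grow faster than linearly. For such an $n$, a simple cycle of $\cG_{3n}$ has length at most $p(3n)<p(3n+1)\le Q(2n)$. Its periodic measure $\mu'$ therefore differs from $\mu$ on some word of length $2n$.

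Put $\nu=\mu'-\mu$. Let $s$ be the largest integer such that $\nu$ vanishes on all words of length $s$. Then $\lfloor3n/R\rfloor\le s<2n$. Choose $u=u_0\cdots u_s$ with $\nu[u]\ne0$. Every word of length at most $3n$ on which $\nu$ is nonzero occurs in $K$.

Let $I=[s/3,2s/3]$, and let $\cW$ be the set of words of $K$, indexed by $[-s,2s]$, that agree with $u$ on $I$. By Proposition~\ref{LR}, each has measure at least $c/s$, and their total measure is at most $C/s$. So $\#\cW\le m_0$ for a constant $m_0$. For each pair of words in $\cW$, mark the nearest position to the left of $I$ at which they differ, and the nearest to the right, if these exist. At most $m_0^2$ positions are marked. By trying $m_0^2+1$ terms of a geometric progression of ratio $3B$, we find an integer $t$ with $c(B)s\le t\le s/(10B)$ such that
$$[-3Bt,-t)\cup(s+t,s+3Bt]$$
contains no marked position.

Let $w=u_{t+1}\cdots u_{s-t-1}$, $\ell=s-2t-1$ and $j=2t+1$. Consider the matrix $\nu[awb]$ indexed by words $a,b$ of length $j$, with $awb$ placed on $[-t,s+t]$. It is nonzero, since $\nu[u]\neq0$. Its rows and columns sum to zero, since $\ell+j=s$. Hence the bipartite graph of its nonzero entries has no vertex of degree one, and it contains a simple cycle. We get distinct words $a_i'$ and distinct words $b_i'$, $i\in\ZZ/m\ZZ$, $m\ge2$, such that $a_i'wb_i'$ and $a_i'wb_{i+1}'$ occur in $K$.

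Extend these $2m$ words to elements of $\cW$; in particular $m\le m_0$. The two extensions containing $a_i'$ agree on $[-t,s-t)$. By the choice of $t$, they agree on $[-3Bt,s-t)$. Let $a_i$ be their common $Bj$ letters preceding $w$, and define $b_i$ symmetrically. Finally, pass to a subsequence along which $j/\ell$ converges.
\end{proof}

\subsection{The perturbation result}

Let $e_1,e_2,\dots$ be the real trigonometric monomials on $\RR^D/\ZZ^D$, ordered by frequency. When we perturb maps we use instead their products with the coordinate vectors of $\RR^D$. In both cases $\|e_n\|_{C^k}\le C(k)n^k$. Put $r_0=6D$. By extension to the torus, each $g$ of class $C^{r_0}$ on $M$ is a sum $\sum c_ne_n$ with $|c_n|\le Cn^{-6}\|g\|_{C^{r_0}}$. So each bounded linear functional $\Xi$ on $C^3$ satisfies, for all $n_1\ge1$,
\begin{equation}\label{expand}
|\Xi(g)|\le C\|g\|_{C^{r_0}}\Big(\max_{n\le n_1}|\Xi(e_n)|+\|\Xi\|/n_1\Big).
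\end{equation}

Fix an integer $A\ge r_0+10$ and then a small $\varepsilon>0$. Let $\PP$ be the product of the uniform probabilities on $[-1,1]^{\NN}$, and set
$$g_\theta=\varepsilon\sum_{n\ge1}n^{-A}\theta_ne_n,\qquad\text{so that}\quad\|g_\theta\|_{C^{A-2}}\le C\varepsilon .$$
We also allow $|\theta_n|\le3$ in this formula, and we write $\partial_n=\partial/\partial\theta_n$. We consider two families.
\begin{itemize}
\item[(F)] $T\in\cA^1$ and $f\in C^1(M)$. Put $T_\theta=T$ and $\varphi_\theta=f+g_\theta$.
\item[(L)] $T\in\cA^\infty$ and $T_\theta=\varpi\circ(T+g_\theta)$. In statements about $\varphi_\theta$ we assume that $T$ is Anosov and put $\varphi_\theta=\pm\log|\det DT_\theta|_{E^u}|$, with a fixed sign.
\end{itemize}
When differentiating in $\theta$, we identify $\Omega(T_\theta)$ with $\Omega(T)$ by the conjugacy.

\begin{thm}\label{pert}
\begin{enumerate}
\item In both families, for $\PP$-almost every $\theta$, either $\varphi_\theta$ is locked, or a contact set of $\varphi_\theta$ contains an infinite minimal set of zero entropy whose coding has rigid frequencies.
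\item In the family {\rm(L)}, $T_\theta$ is free for $\PP$-almost every $\theta$.
\item In the family {\rm(F)} assume also that $T$ is $C^2$ and $f$ is $C^{1,1}$. Then in both families, for $\PP$-almost every $\theta$, if $T_\theta$ is free then $\varphi_\theta$ is locked.
\end{enumerate}
\end{thm}

We first deduce Theorems~\ref{A} and \ref{B}. Theorem~\ref{C} is proved together with part (1).

\begin{proof}[Proof of Theorem~\ref{B}]
Let $k$ be finite. Approximate a given map by a $C^\infty$ map $T$, and take $A\ge k+2$ and $\varepsilon$ small. For almost every $\theta$, the function $\varphi_\theta$ is locked for both signs. By (H1) and Lemma~\ref{open}, the conclusion holds on a $C^2$ neighborhood of $T_\theta$. So it holds on a set that is $C^2$ open and $C^k$ dense for every finite $k$. By smoothing, such a set is also $C^\infty$ dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
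For $q\in\NN$, let $\cF_q$ be the closed ball of radius $q$ in $C^{1,1}(M)$. It is compact in $C^1(M)$. Let $\cR_q$ be the set of $T\in\cA^1$ for which there is a compactly supported probability $\PP_q$ on $C^\infty(M)$, carried by $\{\|g\|_{C^{q+2}}\le2^{-q}\}$, such that
$$\PP_q\{g:(T,f+g)\in\cP\}>1-1/q\qquad\text{for all }f\in\cF_q.$$
Since $\cP$ is open, the left side is lower semicontinuous in $(T,f)$. Hence $\cR_q$ is open.

We check that each free $T\in\cA^2$ lies in $\cR_q$. Take $A\ge q+4$ and $\varepsilon$ small, and let $g^N_\theta$ be the $N$th partial sum of $g_\theta$. The function
$$(N,f)\mapsto\PP\{\theta:(T,f+g^N_\theta)\in\cP\}$$
is lower semicontinuous on the compact space $(\NN\cup\{\infty\})\times\cF_q$. It equals $1$ for $N=\infty$, by Theorem~\ref{pert}(3), (H1) and Lemma~\ref{open}. So the law of $g_\theta^N$ serves as $\PP_q$ when $N$ is large.

By Theorem~\ref{pert}(2), $\cR_q\cap\cA^k$ is dense in $\cA^k$ for finite $k$, and then also for $k=\infty$. Thus $\bigcap_q\cR_q$ meets each $\cA^k$ in a residual set. For $T$ in this set, let $g=\sum_q g_q$, where the $g_q$ are independent with laws $\PP_q$. The law of $g$ has compact support in $C^\infty(M)$. Given $f\in C^2(M)$, we have $f+g-g_q\in\cF_q$ for all large $q$. By Fubini's theorem, $(T,f+g)\in\cP$ with probability at least $1-1/q$ for all large $q$, hence almost surely.
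\end{proof}

\subsection{Proof of Theorem~\ref{pert}(1) and of Theorem~\ref{C}}

For a fixed $\theta$ we write $S=T_\theta$ and $\varphi=\varphi_\theta$.

\paragraph{The first variation.} In the family (F) put $\cL g=g$.

In the family (L), replacing $g_\theta$ by $g_\theta+tg$ changes $S$ with velocity $DS\,X_g$, where
$$X_g=DS^{-1}\,D\varpi(T+g_\theta)\,g$$
is a vector field on $M$. Every $C^{r_0}$ field $X$ equals some $X_g$ with $\|g\|_{C^{r_0}}\le C\|X\|_{C^{r_0}}$. The points of $\Omega(S)$ move with velocity $Z$, the unique bounded solution of
\begin{equation}\label{Z}
Z\circ S=DS\,(Z+X),\qquad X=X_g.
\end{equation}
Let $P$ be the projection onto $E^u$ along $E^s$, and put $\eta(v)=\tr(P\,DS^{-1}\nabla_vDS)$. By hyperbolicity there is a unique continuous field of covectors $\omega$ on $\Omega(S)$ with $\omega-S^*\omega=\eta$. Define
$$\cL g=\tr(P\,\nabla X_g)+\omega(X_g).$$
In both families $\cL$ is a differential operator with continuous coefficients. In particular, $\cL(\zeta g)=\zeta\cL g$ wherever $\zeta$ is locally constant.

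\begin{lem}\label{test}
Up to sign and a coboundary of a continuous function, $\partial_n\varphi_\theta$ equals $\varepsilon n^{-A}\cL e_n$. Moreover, for every $z\in\Omega(S)$:
\begin{enumerate}
\item there is $g$ with $\|g\|_{C^{r_0}}\le C$ and $|\cL g-1|\le Cd(\cdot,z)$;
\item the indicator of $\{z\}$ is a bounded pointwise limit of functions $\cL g$ with $g\in C^{r_0}$;
\item if $z'\in\Omega(S)$ is close to $z$ on its local stable or unstable manifold, there is $g$ with $\|g\|_{C^{r_0}}\le C$ and $|\cL g(z')-\cL g(z)|\ge d(z,z')/2$.
\end{enumerate}
\end{lem}
\begin{proof}
This is clear for (F). For (L), identify the tangent spaces along the moving points by parallel transport. Measure volume on each moving unstable space through the projection $P$ onto the unperturbed one. This changes the logarithm of the Jacobian by a coboundary. The first order motion of $E^u$ is a map $E^u\to E^s$, and it is annihilated by $P\,DS$. The velocity of the derivative is $DS\,\nabla X+\nabla_{Z+X}DS$. So the logarithm of the Jacobian has derivative $\tr(P\nabla X)+\eta(Z+X)$. By \eqref{Z},
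$$\eta(Z+X)=\omega(X)+\omega(Z)-\omega(Z)\circ S,$$
which proves the first assertion.

Use normal coordinates $x$ centered at $z$, with a fixed cutoff away from $z$, and let $d_u=\dim E^u$. For (1) take $X(x)=x/d_u$. For (2) multiply this field by $\psi(x/\rho)$, where $\psi$ is a bump function equal to $1$ near $0$, and let $\rho\to0$. For (3) take $X(x)=\lambda(x)x$, where $\lambda$ is a linear form of norm one with $\lambda(z')=|z'|$. Then $\cL g(z)=0$ and
$$\cL g(z')=d_u|z'|+\lambda(Pz')+O(|z'|^2).$$
Here $\lambda(Pz')$ is $o(|z'|)$ in the stable case and $|z'|+o(|z'|)$ in the unstable case.
\end{proof}

\paragraph{Measures of small cost are close.} The functions $\varphi_\theta$ and $\partial_n^2\varphi_\theta$ are bounded uniformly in $n$ and $\theta$. Let $\beta_n(t)$ be $\beta(\varphi_\theta)$ as a function of $t=\theta_n$. Then $\beta_n(t)+Ct^2$ is convex and bounded on $[-3,3]$, so its second derivative has bounded mass on $[-2,2]$. Put
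$$M_n(\theta)=\sup_{0<h\le1}h^{-2}\big(\beta_n(\theta_n+h)+\beta_n(\theta_n-h)-2\beta_n(\theta_n)\big).$$
The Hardy--Littlewood maximal inequality gives $\PP\{M_n>s\}\le C/s$. By the Borel--Cantelli lemma, almost every $\theta$ satisfies
\begin{equation}\label{good}
\sup_n n^{-2}M_n(\theta)<\infty .
\end{equation}
Fix such a $\theta$, and let $\nu,\nu'$ have cost at most $\delta\le1$. Bounding $\beta_n(\theta_n+h)$ from below with $\nu$, and $\beta_n(\theta_n-h)$ with $\nu'$, we get
$$h\int\partial_n\varphi_\theta\,d(\nu-\nu')\le2\delta+Cn^2h^2\qquad(|h|\le1).$$
The choice $h=\pm\sqrt\delta/n$ gives $|\int\cL e_n\,d(\nu-\nu')|\le Cn^{A+1}\sqrt\delta$. Let $\tau=1/(2A+4)$. Then \eqref{expand} with $n_1=\delta^{-\tau}$ gives
\begin{equation}\label{stable}
\Big|\int\cL g\,d(\nu-\nu')\Big|\le C\delta^\tau\|g\|_{C^{r_0}}.
\end{equation}
By Lemma~\ref{test}(2), all maximizing measures give the same mass to each point. Hence \emph{a periodic maximizing measure, if there is one, is the only maximizing measure}.

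Now suppose that $\nu,\nu'$ are periodic, with periods at most $q$ and cost at most $\delta$. Let $\psi$ have Lipschitz norm at most one. Group the points of the two orbits into the classes generated by the relation $d\le\rho$. The classes have diameter at most $2q\rho$ and are $\rho$ apart. For each class, choose a point $z$ in it, take the function of Lemma~\ref{test}(1), and multiply it by $\psi(z)$ and by a bump function equal to $1$ near this class and to $0$ near the others. The sum $g$ has $\|g\|_{C^{r_0}}\le Cq\rho^{-r_0}$, and $|\cL g-\psi|\le Cq\rho$ on both orbits. With $\tau'=\tau/(r_0+1)$ and $\rho=\delta^{\tau'}$, \eqref{stable} gives
\begin{equation}\label{wass}
\Big|\int\psi\,d(\nu-\nu')\Big|\le Cq\,\delta^{\tau'}.
\end{equation}

\paragraph{Zero entropy.} Let $v$ be any sub-action. If there is a periodic maximizing measure, put $K=K(v)$. This set is uniquely ergodic, and it has zero entropy by the variational principle.

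Otherwise let $K$ be a minimal subset of $K(v)$, which must be infinite. The orbits $\Gamma_L$ of Lemma~\ref{BQ} have cost at most $Ce^{-cL}$, because $F$ is H\"older and vanishes on $K$. Apply \eqref{wass} to $\Gamma_L$ and $\Gamma_{L+1}$, with $\psi$ the distance to either orbit. Their Hausdorff distance is then at most $Ce^{-cL}$. So $\Gamma_L$ converges exponentially fast to a compact invariant subset of $K$, which is $K$ by minimality. Since $\#\Gamma_L=e^{o(L)}$, the set $K$ has zero box dimension, and hence zero entropy.

\paragraph{Exact equality of frequencies.} Code $K$. In both cases $K$ has a unique minimal subset, on which each orbit accumulates in both directions of time. So the graphs $\cG_L$ are strongly connected.

A simple cycle of $\cG_L$ gives a periodic orbit in $K_L$ with period at most $p(L)=e^{o(L)}$ and cost at most $Ce^{-cL}$. Let $w$ be a word of length at most $L/R$, and apply \eqref{wass} to a cutoff of $[w]$. By \eqref{cutoff}, if $R$ is a large constant and $L$ is large, the frequencies of $w$ in two simple cycles differ by at most
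$$e^{CL/R-cL+o(L)}<p(L)^{-2}.$$
They are fractions with denominators at most $p(L)$, so they are equal.

The distribution of edges of $\cG_L$ given by a closed walk, or by an invariant measure on $K$, is a convex combination of those given by simple cycles. All of these therefore assign the same frequency to $w$. If $w$ occurs in $K$ this frequency is positive, by strong connectivity. Thus $K$ is uniquely ergodic with full support, and so it is minimal. After enlarging $R$ to cover short words, we see that $K$ has rigid frequencies. In the periodic case, minimality says that $K(v)$ is the periodic orbit for every $v$, so $\varphi$ is locked. This proves Theorem~\ref{pert}(1). \qed

\begin{proof}[Proof of Theorem~\ref{C}]
Take $A\ge r+2$ in the family (F). Condition \eqref{good} depends only on the function $f+g_\theta$ and defines a Borel subset of $C^r(M)$. We have shown that this set is prevalent. For its elements, \eqref{stable} shows that the maximizing measure is unique. Its support is the set $K$ above, and Proposition~\ref{LR} applies if $K$ is infinite.
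\end{proof}

\subsection{Proof of Theorem~\ref{pert}(2)}

Let $X_n$ be the vector field with $\partial_nT_\theta=DT_\theta\,X_n$. The $X_n$ span a dense subspace of the $C^1$ vector fields. Apart from smoothness, this is all we use about the family. It also holds for the family $T_\theta^{-1}$, so it is enough to exclude strong connections of $T_\theta$. Extend $T_\theta$ to $\RR^D$ as $T_\theta\circ\varpi$ times a bump function equal to $1$ near $M$, and extend covectors by zero on the normal spaces.

\paragraph{A strong connection can be broken.} Let $(x,y,\xi)$ be a strong connection of $S=T_\theta$ in a minimal set $K$, and code $K$. After replacing the connection by an iterate, we may assume that $x$ and $y$ have the same letters at negative times and different letters at time $0$. Write
$$x_q=S^{-q}x,\qquad y_q=S^{-q}y,\qquad\xi_q=\xi\circ DS^q(x_q).$$
For a $C^1$ field $X$, let $Z$ solve \eqref{Z}, and put $\Lambda_q(X)=\xi_q(Z(y_q)-Z(x_q))$. Then
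$$\Lambda_{q-1}-\Lambda_q=\xi_{q-1}\Big[\big(DS(y_q)-DS(x_q)\big)(Z+X)(y_q)+DS(x_q)\big(X(y_q)-X(x_q)\big)\Big],$$
so by \eqref{strong},
\begin{equation}\label{incr}
|\Lambda_{q-1}(X)-\Lambda_q(X)|\le Ce^{aq}\big(e^{-bq}|(Z+X)(y_q)|+|X(y_q)-X(x_q)|\big).
\end{equation}
Hence $\Lambda=\lim\Lambda_q$ is a bounded linear functional on $C^1$ fields.

\begin{Claim}
$\Lambda\ne0$. Consequently $\Lambda(X_n)\ne0$ for some $n$.
\end{Claim}
\begin{proof}[Proof of the Claim]
The covectors $\xi_q$ vanish on $E^s$, their norms tend to infinity, and $E^u(y_q)$ approaches $E^u(x_q)$. So for large $q$ there is a unit vector $u\in E^u(y_q)$ with $\xi_q(u)\ge1$. Choose a smooth field $V$ with $V(y)=-DS^qu$. Let $\zeta_J$ be a cutoff of the cylinder of $y$ on $[-J,0]$, and put $X^J=\zeta_JV$.

Since $K$ has no periodic point, the common past of $x$ and $y$ is not eventually periodic. So $\zeta_J\to0$ as $J\to\infty$ at every point of the orbit of $x$, and at every point of the orbit of $y$ except $y$. The corresponding solutions $Z^J$ are uniformly bounded and satisfy
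$$Z^J(x_i)\to0,\qquad Z^J(y_i)\to DS^{q-i}u\qquad(i\ge0).$$
For $i\ge1$ we have $\zeta_J(x_i)=\zeta_J(y_i)$, so $|X^J(y_i)-X^J(x_i)|\le C(V)\,\zeta_J(y_i)e^{-bi}$. Summing \eqref{incr} and using dominated convergence, we obtain
$$\liminf_{J\to\infty}\Lambda(X^J)\ge1-C\sum_{i>q}e^{(a-b)i},$$
with $C$ independent of $q$. This is positive for large $q$.
\end{proof}

\paragraph{The set of bad parameters.} Fix rationals $0<a<b$ and integers $n,C_*$, and put $R_*=\lceil b/\gamma\rceil+1$. Fix a coded set $Y$ with $4R_*h_{\rm top}(Y)<b-a$. Let $\cB$ be the set of $\theta$ for which there are $x,y\in Y$ and a unit covector $\xi$ that satisfy \eqref{strong} with the constant $C_*$, and
$$|\Lambda_q(X_n)|\ge1/C_*\qquad\text{for all }q\ge C_*.$$
The set $\cB$ is closed. By the Claim, countably many such sets cover all parameters with a strong connection. It remains to show that $\cB$ meets each line in the $n$th coordinate direction in a null set.

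Take two points of $\cB$ on such a line, with $n$th coordinates $\theta_n$ and $\theta_n+t$. Suppose that their pairs $(x,y)$ and $(x',y')$ have the same letters on $[-R_*L,R_*L]$. Let $x_i(t),y_i(t)$ be the continuations of $x_i,y_i$ to the second parameter. For $0\le i\le L$ they are $Ce^{-bL}$-close to $x'_i,y'_i$. Therefore the vectors $W_i(t)=y_i(t)-x_i(t)$ and $W_i(0)$ both have length at most $Ce^{-bi}$.

Put $E_i=W_i(t)-W_i(0)$, so that $|E_i|\le C|t|$. We have $W_{i-1}(t)=A_i(t)W_i(t)$, where $A_i(t)$ is the mean of the derivative of the map over the segment from $x_i(t)$ to $y_i(t)$. Since $\|A_i(t)-A_i(0)\|\le C|t|$ and $\|A_i(0)-DS(x_i)\|\le Ce^{-bi}$,
$$E_{i-1}=DS(x_i)E_i+O(|t|e^{-bi}).$$
Apply $\xi_{i-1}$ and sum over $q<i\le L$. This gives
$$|\xi_qE_q|\le C|t|e^{-(b-a)q}+Ce^{-(b-a)L}.$$
On the other hand, $\xi_qE_q=t\Lambda_q(X_n)+O(e^{aq}t^2)$. Fix $q$ large and then $t_0$ small. We conclude that $|t|\le t_0$ implies $|t|\le Ce^{-(b-a)L}$.

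The intersection of $\cB$ with the line is thus covered by $Cp_Y(2R_*L+1)^2$ intervals of length $Ce^{-(b-a)L}$, where $p_Y$ counts the words of $Y$. By the choice of $Y$, their total length tends to $0$ as $L\to\infty$. \qed

\subsection{Proof of Theorem~\ref{pert}(3)}

\paragraph{Rectangles.} Let $Y=K_N$ be a coded set. If $x,y\in Y$ agree on a specified interval of length at least $N$, let $[x,y]\in Y$ be the sequence that follows $x$ up to that interval and $y$ afterwards. A function $G$ on $Y$ is \emph{$\kappa$-regular} with constant $C$ if:
\begin{itemize}
\item[(a)] $|G(x)-G(y)|\le C(e^{-\kappa p}+e^{-\kappa q})$ when $x,y$ agree on $(-p,q)$, with $0\le p,q\le\infty$;
\item[(b)] $|G(x)+G(y)-G([x,y])-G([y,x])|\le Ce^{-\kappa(p+q)}$ when $x,y$ agree on $[-p,q]$, with $p,q\ge0$ and $p+q\ge N$.
\end{itemize}
A hyperbolic set of $S$ has \emph{rate above $\kappa$} if, for some $q\ge1$, the norms of $DS^q|_{E^s}$ and $DS^{-q}|_{E^u}$ are everywhere less than $e^{-\kappa q}$.

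\begin{lem}\label{rect}
Suppose that $Y$ has rate above $\kappa>0$ for $T_\theta$. Then $\cL g$ is $\kappa$-regular with constant $C\|g\|_{C^3}$. The functions $\varphi_{\theta'}$, $\partial_n\varphi_{\theta'}$ and $\partial_n^2\varphi_{\theta'}$ are $\kappa$-regular with a constant independent of $n$ and of $\theta'$ near $\theta$.
\end{lem}
\begin{proof}
We first prove a general statement. Let $\widehat S$ be a $C^2$ diffeomorphism of a manifold, and let $Y$ be embedded equivariantly as a hyperbolic set of $\widehat S$ with rate above $\kappa$. Then each $C^{1,1}$ function $G$ is $\kappa$-regular on $Y$, with constant $C\|G\|_{C^{1,1}}$.

Fix a small $\delta$. There is $n_0$ such that sequences agreeing on $[-p,q]$ have $\delta$-close orbits at the times $-p+n_0\le t\le q-n_0$. Property (a) is then the usual hyperbolic estimate. By (a), the left side of (b) is at most $Ce^{-\kappa\max(p,q)}$, so we may assume $p,q>n_0$.

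Use exponential charts along the orbit of $x$. For $t$ in the above range, let $u_t,s_t,y_t$ be the coordinates of the $t$th iterates of $[x,y]$, $[y,x]$ and $y$. Put $D_t=y_t-u_t-s_t$ and $\mathfrak m=e^{-\kappa(p+q)}$. By (a), $|u_t||s_t|\le C\mathfrak m$ throughout the range, and $|D_t|\le C\mathfrak m$ at its two ends. Comparing $y_t$ with $u_t+s_t$, we see that each $C^{1,1}$ map $G$ satisfies
\begin{equation}\label{taylor}
G(y_t)-G(u_t)-G(s_t)+G(0)=DG(0)D_t+O(|u_t||s_t|+\delta|D_t|).
\end{equation}
For $G=\widehat S$ this reads $D_{t+1}=D\widehat S\,D_t+O(\mathfrak m+\delta|D_t|)$. Solve for the stable component from the left end and for the unstable component from the right end. We get
$$\max_t|D_t|\le C\mathfrak m+C'\delta\max_t|D_t|,$$
with $C'$ independent of $\delta$. For small $\delta$ this gives $|D_0|\le C\mathfrak m$, and \eqref{taylor} gives (b). The constants are locally uniform when $\widehat S$ varies in $C^2$ and the embedding varies in $C^0$.

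This proves the lemma for (F). For (L), let $\widehat S$ act on triples consisting of a point, a projection of rank $d_u$ and a covector, by
$$(x,P,\omega)\mapsto\big(Sx,\ DS\,P\,DS^{-1},\ (\omega-\eta_{x,P})\circ DS^{-1}\big).$$
Here $\eta_{x,P}$ is given by the formula for $\eta$. The map $x\mapsto(x,P(x),\omega(x))$ embeds $Y$ equivariantly. Along its image $D\widehat S$ is block triangular. The diagonal blocks are $DS$, the action of $DS$ on ${\rm Hom}(E^s,E^u)\oplus{\rm Hom}(E^u,E^s)$, and its action on covectors. Each is hyperbolic with rate above $\kappa$, and hence so is $D\widehat S$. Since $\cL g$ is a $C^2$ function of the triple, with norm at most $C\|g\|_{C^3}$, the first assertion follows.

For the second, let $S_t$ be the map obtained by adding $t$ to $\theta_n'$. Consider the action on $2$-jets at $t=0$ of curves $(x(t),P(t))$ that is induced by applying $S_t$ at time $t$. The jets of the continuations of the points $(x,P(x))$, $x\in Y$, form an invariant copy of $Y$. The derivative of this action is again block triangular, with diagonal blocks from the list above. The three functions in the statement are $C^2$ functions of the jet. The constants are uniform in $n$ because the set $\{n^{-A}e_n:n\ge1\}\cup\{0\}$ is compact in $C^{10}$.
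\end{proof}

\paragraph{The cost of a cycle.} An \emph{$\ell$-cycle} in $Y$, where $\ell>N$, is a family of points $z_i\in Y$, $i\in\ZZ/m\ZZ$, that agree on $[0,\ell)$. Put $z_i'=[z_i,z_{i+1}]$ and
$$\Delta_t(G)=\sum_i\big(G(S^tz_i)-G(S^tz_i')\big),\qquad\Delta(G)=\sum_{t\in\ZZ}\Delta_t(G).$$
The point $z_i'$ has the past of $z_i$ and the future of $z_{i+1}$. So the series converges for H\"older $G$, and it vanishes on coboundaries of continuous functions. If $G$ is $\kappa$-regular, then
\begin{equation}\label{three}
|\Delta_t(G)|\le Cm\cdot\begin{cases}e^{-\kappa(\ell-t)}&\text{if }t<\ell,\\ e^{-\kappa\ell}&\text{if }0\le t<\ell,\\ e^{-\kappa t}&\text{if }t\ge0.\end{cases}
\end{equation}
For the first bound pair $z_i'$ with $z_i$, and for the third pair it with $z_{i+1}$. For the second, write $G_{ik}=G(S^t[z_i,z_k])$. Replacing $G_{ik}$ by $G_{ik}-G_{i1}-G_{1k}+G_{11}$ does not change $\Delta_t$, and (b) applies to this expression. Summing over $t$ gives
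\begin{equation}\label{total}
|\Delta(G)|\le Cm\ell e^{-\kappa\ell}.
\end{equation}

\paragraph{Very cheap cycles are improbable.} For each coded set $Y$, and each word of $Y$ indexed by $[-\ell,2\ell)$, fix a point of $Y$ extending it. Call a cycle \emph{standard} if it consists of such points. By Lemma~\ref{rect} with a small $\kappa$, the function $\Delta(\varphi_\theta)$ and its first two derivatives in $\theta_n$ are continuous in $\theta$.

Fix positive rationals $\kappa,\sigma$, an integer $m_0$, and a coded set $Y$ with $4m_0h_{\rm top}(Y)<\sigma$. For large $\ell$ there are at most $e^{\sigma\ell}$ standard $\ell$-cycles with $m\le m_0$. Call $\theta$ \emph{$\ell$-bad} if, for one of these cycles and some $n\le e^{\sigma\ell}$, the function $\Phi(\theta)=e^{\kappa\ell}\Delta(\varphi_\theta)$ satisfies
\begin{equation}\label{bad}
|\Phi(\theta)|\le e^{-8\sigma\ell},\qquad|\partial_n\Phi(\theta)|\ge e^{-\sigma\ell},\qquad|\partial_n^2\Phi(\theta')|\le e^{\sigma\ell}.
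\end{equation}
The last bound is required for all $\theta'$ obtained by changing $\theta_n$ by at most $e^{-3\sigma\ell}$.

\begin{lem}\label{BC}
Almost every $\theta$ is $\ell$-bad for only finitely many $\ell$, simultaneously for all choices of $(\kappa,\sigma,m_0,Y)$.
\end{lem}
\begin{proof}
Fix the cycle and $n$. Cut each line in the $n$th direction into intervals of length $e^{-3\sigma\ell}$. On an interval containing a solution of \eqref{bad} we have $|\partial_n\Phi|\ge e^{-\sigma\ell}/2$, so the solutions in it have measure at most $4e^{-7\sigma\ell}$. Thus \eqref{bad} has probability $O(e^{-4\sigma\ell})$, and being $\ell$-bad has probability $O(e^{-2\sigma\ell})$. This is summable, and there are countably many choices of the data.
\end{proof}

From now on $\theta$ satisfies the conclusions of Theorem~\ref{pert}(1) and Lemma~\ref{BC}. Suppose that $S=T_\theta$ is free and that $\varphi=\varphi_\theta$ is not locked. Let $K\subset K(v)$ be the infinite minimal set with rigid frequencies, and $\mu$ its invariant measure. We will show that $\theta$ is $\ell$-bad infinitely often, which is a contradiction.

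\paragraph{Orbits separate at the slowest rate.} This is the only place where freeness is used.

\begin{lem}\label{slow}
Let $\chi^u$ be the smallest positive Lyapunov exponent of $\mu$, and let $\chi'>\chi^u$. For large $N$ there is $c>0$ such that
$$d(S^{-t}x,S^{-t}y)\ge ce^{-\chi't}\qquad(t\ge0)$$
whenever $x,y\in K_N$ agree at all negative times and differ at time $0$. The same statement holds for $S^{-1}$.
\end{lem}
\begin{proof}
Let $\phi_t(x)=\log\|\wedge^iDS^t(x)\|$. By Kingman's theorem, $\phi_t/t$ converges in $\mu$-measure to a constant $\lambda$. We claim that the convergence is uniform on $K$. We have $|\phi_t\circ S-\phi_t|\le C$. Also $\phi_t$ has Lipschitz constant at most $e^{Ct}$, so it varies by at most $1$ on cylinders over $[-C't,C't]$, for a suitable $C'$. Suppose that $|\phi_t(x)/t-\lambda|>2\delta$ with $t$ large. Then $|\phi_t/t-\lambda|>\delta$ on the first $c(\delta)t$ images of the cylinder containing $x$. By Proposition~\ref{LR} these images are disjoint if $c(\delta)$ is small, and each has measure at least $c/t$. This contradicts convergence in measure.

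Bochi and Gourmelon \cite{BG} proved that a uniform exponential gap between consecutive singular values gives a dominated splitting. We therefore have a continuous invariant splitting
$$T_KM=E^s\oplus E^w\oplus E^{uu}.$$
Here $E^w$ has the single exponent $\chi^u$, and the exponents of $E^{uu}$ are larger; possibly $E^{uu}=0$. Choose $\chi^u<a<b$ with $a<\chi'$ and with $b$ below the exponents of $E^{uu}$. Over a uniquely ergodic system, the top exponent of a continuous cocycle bounds its growth rate uniformly \cite{Fu}. So for some $q$ the map $DS^{-q}$ multiplies lengths by at least $2e^{-aq}$ on $E^w$, and by at most $e^{-bq}/2$ on $E^{uu}$.

Extend the splitting continuously to a neighborhood of $K$. For a pair $x,y$ as in the statement, consider the vector from $S^{-qt}x$ to $S^{-qt}y$ in exponential coordinates. Let $w_t$ and $u_t$ be the lengths of its components in $E^w$ and $E^{uu}$. For $t\ge t_0$ this vector is short and nearly tangent to $E^u$. If $t_0$ and $N$ are large, then for $t\ge t_0$,
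$$w_{t+1}\ge2e^{-aq}w_t-\tfrac12e^{-bq}\max(w_t,u_t),\qquad u_{t+1}\le e^{-bq}\max(w_t,u_t).$$
Once $w_t>u_t$, this inequality persists, and $w_{t+1}\ge e^{-aq}w_t$ from then on.

If it never holds for a pair in $K$, then $d(S^{-t}x,S^{-t}y)\le Ce^{-bt}$. A nonzero covector annihilating $E^s\oplus E^{uu}$ then gives a strong connection, which is excluded. By compactness there is $t_1\ge t_0$ with $w_{t_1}>u_{t_1}$ for all pairs in $K$, and hence for all pairs in $K_N$ when $N$ is large. These pairs form a compact set disjoint from the diagonal, and the lemma follows.
\end{proof}

\paragraph{Fix constants.} Let $\chi>0$ be the smallest absolute value of a Lyapunov exponent of $\mu$. We assume that $\chi=\chi^u$. The other case follows by exchanging past and future in the argument below, since Proposition~\ref{cycle}, Lemma~\ref{test}(3) and \eqref{three} are symmetric.

Take $C_0$ and $m_0$ from Propositions~\ref{LR} and \ref{cycle}. By \eqref{cutoff} there is $C_1\ge1$, independent of $N$ and $j$, such that
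\begin{equation}\label{C1}
\|\zeta g\|_{C^{r_0}}\le e^{C_1j}
\end{equation}
whenever $\zeta$ is the cutoff of a cylinder with positions in $[-21C_0j,21C_0j]$ and $g$ is given by Lemma~\ref{test}(3). Put $C_2=(2A+3)C_1$. Now choose, in this order:
\begin{itemize}
\item an integer $B>\max(100C_0,20C_2/\chi)$, and then $\rho\le1/B$ and the pairs $(\ell,j)$ of Proposition~\ref{cycle};
\item rationals $\sigma,\kappa$ with $C_2\rho<\sigma<\chi B\rho/20$ and $\chi/(1+\rho)<\kappa<\chi$;
\item $N$ so large that $Y=K_N$ has rate above $\kappa$, that $4m_0h_{\rm top}(Y)<\sigma$, and that Lemma~\ref{slow} holds with $\chi'=\kappa(1+\rho)$.
\end{itemize}
The condition on the rate can be met because $K$ has rate above $\kappa$, by \cite{Fu}.

For each large pair $(\ell,j)$, take a standard $\ell$-cycle $(z_i)$ in which $z_i$ reads $a_iwb_i$, with $w$ on $[0,\ell)$. Since $j\sim\rho\ell$, constants and powers of $\ell$ are $e^{o(j)}$. The third condition in \eqref{bad} follows from Lemma~\ref{rect} and \eqref{total}. We check the other two.

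\paragraph{The cycle is cheap.} Write $\Delta^{x,y}$ for the functional of the cycle formed by two points $x,y$. Suppose that $x,y\in Y$ agree on $[-Bj,\ell)$ or on $[0,\ell+Bj)$. Then \eqref{total}, applied to this longer interval, gives
\begin{equation}\label{swap}
|\Delta^{x,y}(F)|=|\Delta^{x,y}(\varphi)|\le\Sigma:=C\ell e^{-\kappa(\ell+Bj)}.
\end{equation}
Changing one point $z_i$ before time $-Bj$, or from time $\ell+Bj$ on, changes $\Delta(\varphi)$ by a term of this form. Up to an error $2m\Sigma$ we may therefore assume, for this estimate, that all $z_i$ lie in $K$.

For $x,y\in K$ that read $w$ on $[0,\ell)$, put
$$c(x,y)=\sum_{t\in\ZZ}F(S^t[x,y])\ge0 .$$
Since $F$ vanishes on $K$, we have $\Delta(\varphi)=\sum_ic(z_i,z_{i+1})$ and $c(x,y)+c(y,x)=-\Delta^{x,y}(F)$.

Choose $y\in K$ reading $a_iwb_{i+1}$. By \eqref{swap} and nonnegativity, $c(z_i,y)\le\Sigma$ and $c(y,z_{i+1})\le\Sigma$. Moreover,
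$$c(z_i,z_{i+1})-c(z_i,y)-c(y,z_{i+1})=\Delta^{z_i',y}(F)\le\Sigma .$$
Thus $0\le c(z_i,z_{i+1})\le3\Sigma$, and the standard cycle satisfies $|\Delta(\varphi)|\le5m_0\Sigma$. Since $\kappa B\rho>\chi B\rho/2>10\sigma$, the first condition in \eqref{bad} holds for large $\ell$.

\paragraph{A smooth perturbation detects the cycle.} Put $J=20C_0j$, so that $J+10j<\ell$. The points $z_1$ and $z_1'$ first differ at a time in $[\ell,\ell+j)$. By Lemma~\ref{slow}, and since $\rho\ell\le2j$,
$$d(S^Jz_1,S^Jz_1')\ge ce^{-\kappa(1+\rho)(\ell+j-J)}\ge ce^{-\kappa(\ell-J+3j)}.$$
Apply Lemma~\ref{test}(3) to these two points, obtaining $g$. Let $\zeta$ be the cutoff of the cylinder on $[-J-j,0)$ that contains $S^Jz_1$. On $Y$ we have
$$G:=\cL(\zeta g)=\zeta\,\cL g .$$
The value $\zeta(S^tz)\in\{0,1\}$ depends only on the letters of $z$ in $[t-J-j,t)$. We estimate $\Delta_t(G)$ in five ranges, using the $\kappa$-regularity of $\cL g$.
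\begin{itemize}
\item $t=J$. The $a_i$ have distinct suffixes of length $j$, so only $z_1$ and $z_1'$ contribute. Hence $|\Delta_J(G)|\ge ce^{-\kappa(\ell-J+3j)}$.
\item $0<|t-J|<10j$. Here $\zeta$ vanishes at all $2m$ points. Otherwise the subword of $w$ on $[J/2,J)$ would occur again in $w$ at distance less than $10j=J/(2C_0)$, contrary to Proposition~\ref{LR}.
\item $t\le J-10j$. Here $\zeta(S^tz_i)=\zeta(S^tz_i')$. As in the first line of \eqref{three}, these times contribute at most $Ce^{-\kappa(\ell-J+10j)}$ in total.
\item $J+10j\le t<\ell$. Here $\zeta$ has the same value at all $2m$ points. By the second line of \eqref{three}, these times contribute at most $C\ell e^{-\kappa\ell}$.
\item $t\ge\ell$. Here $\zeta(S^tz_{i+1})=\zeta(S^tz_i')$. As in the third line of \eqref{three}, these times contribute at most $Ce^{-\kappa\ell}$.
\end{itemize}
Since $J\ge20j$, the term $t=J$ dominates, and $|\Delta(G)|\ge e^{-\kappa\ell}$ for large $\ell$.

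The functional $\Xi=e^{\kappa\ell}\Delta\circ\cL$ has norm at most $C\ell$ on $C^3$, by Lemma~\ref{rect} and \eqref{total}. We have just shown that $|\Xi(\zeta g)|\ge1$. By \eqref{C1} and \eqref{expand} with $n_1=e^{2C_1j}$, there is $n\le e^{2C_1j}$ with $|\Xi(e_n)|\ge e^{-2C_1j}$. For large $\ell$ we have $n\le e^{\sigma\ell}$, and Lemma~\ref{test} gives
$$|\partial_n\Phi(\theta)|=\varepsilon n^{-A}|\Xi(e_n)|\ge e^{-C_2j}\ge e^{-\sigma\ell}.$$
This is the second condition in \eqref{bad}.

So $\theta$ is $\ell$-bad for infinitely many $\ell$, contrary to Lemma~\ref{BC}. Hence $\varphi_\theta$ is locked, and Theorem~\ref{pert} is proved. \qed

\begin{thebibliography}{99}

\bibitem{Bo} J. Bochi, Ergodic optimization of Birkhoff averages and Lyapunov exponents, \emph{Proc. ICM 2018}; arXiv:1712.01612.

\bibitem{BG} J. Bochi and N. Gourmelon, Some characterizations of domination, \emph{Math. Z.} 263 (2009), 221--231.

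\bibitem{BZ} J. Bochi and Y. Zhang, Ergodic optimization of prevalent super-continuous functions, \emph{Int. Math. Res. Not.} (2016), 5988--6017.

\bibitem{BC} C. Bonatti and S. Crovisier, Center manifolds for partially hyperbolic sets without strong unstable connections, \emph{J. Inst. Math. Jussieu} 15 (2016), 785--828.

\bibitem{Bou} T. Bousch, Le lemme de Ma\~n\'e-Conze-Guivarc'h pour les syst\`emes amphi-dynamiques rectifiables, \emph{Ann. Fac. Sci. Toulouse Math.} 20 (2011), 1--14.

\bibitem{BQ} X. Bressaud and A. Quas, Rate of approximation of minimizing measures, \emph{Nonlinearity} 20 (2007), 845--853.

\bibitem{C} G. Contreras, Ground states are generically a periodic orbit, \emph{Invent. Math.} 205 (2016), 383--412.

\bibitem{CLT} G. Contreras, A. Lopes and Ph. Thieullen, Lyapunov minimizing measures for expanding maps of the circle, \emph{Ergodic Theory Dynam. Systems} 21 (2001), 1379--1409.

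\bibitem{DL} D. Damanik and D. Lenz, A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem, \emph{Duke Math. J.} 133 (2006), 95--123.

\bibitem{Fu} A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997), 797--815.

\bibitem{GSZ} R. Gao, W. Shen and R. Zhang, Typicality of periodic optimization over an expanding circle map, arXiv:2501.10949.

\bibitem{HHJL} Z. Hao, Y. Huang, O. Jenkinson and Z. Li, Joint typical periodic optimization: systems with stable hyperbolicity, arXiv:2605.01550.

\bibitem{HKL} Z. Hao, I. Koval and Z. Li, Prevalence of the periodicity of maximizing measures, arXiv:2611.34744.

\bibitem{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu and Y. Zhang, Ergodic optimization theory for a class of typical maps, arXiv:1904.01915.

\bibitem{HXY} W. Huang, L. Xu and D. Yang, Lyapunov optimizing measures and periodic measures for $C^2$ expanding maps, arXiv:2104.04213.

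\bibitem{HO} B. Hunt and E. Ott, Optimal periodic orbits of chaotic systems occur at low period, \emph{Phys. Rev. E} 54 (1996), 328--337.

\bibitem{HSY} B. Hunt, T. Sauer and J. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992), 217--238.

\bibitem{JM} O. Jenkinson and I. Morris, Lyapunov optimizing measures for $C^1$ expanding maps of the circle, \emph{Ergodic Theory Dynam. Systems} 28 (2008), 1849--1860.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem{KKPW} A. Katok, G. Knieper, M. Pollicott and H. Weiss, Differentiability and analyticity of topological entropy for Anosov and geodesic flows, \emph{Invent. Math.} 98 (1989), 581--597.

\bibitem{Mo} I. Morris, Maximizing measures of generic H\"older functions have zero entropy, \emph{Nonlinearity} 21 (2008), 993--1000.

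\bibitem{YH} G. Yuan and B. Hunt, Optimal orbits of hyperbolic systems, \emph{Nonlinearity} 12 (1999), 1207--1224.

\end{thebibliography}

\end{document}
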